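\documentclass[12pt]{article}
\usepackage{amsmath, amsfonts, amsthm, amssymb}
\usepackage[margin=1in]{geometry}

\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{ques}[thm]{Question}

\renewcommand{\ge}{\geqslant}
\renewcommand{\le}{\leqslant}
\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dimA}{\dim_{\mathrm{A}}}
\newcommand{\dimqA}{\dim_{\mathrm{qA}}}
\newcommand{\dimH}{\dim_{\mathrm{H}}}
\DeclareMathOperator{\vol}{vol}

\allowdisplaybreaks

\title{Assouad type dimensions for typical self-affine sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

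\begin{document}

\maketitle

\begin{abstract}
We prove an analogue of Falconer's dimension formula for Assouad type dimensions in $\R^d$, for every $d$. Suppose the linear parts of a self-affine system have norm less than $1/2$ and are diagonal, conformal or dominated. Then, for almost every choice of translations, the quasi-Assouad dimension equals the affinity dimension. So does the Assouad dimension, if the set is strongly separated and has dimension at least $d-1$. For the same systems we extend Falconer's formula for the $L^q$ dimensions from $1<q\le 2$ to all $q>1$. For general matrices, the quasi-Assouad and $L^q$ formulae can both fail on an open set of translations.
\end{abstract}

\section{Introduction} \label{intro}

The Assouad dimension measures the densest part of a set. For self-affine sets, explicit formulae for it have come mainly from constructions in which the pieces line up in columns. Mackay \cite{mackay} and Fraser \cite{fraser} treated planar carpets. Fraser and Howroyd \cite{fraserhowroyd} treated Bedford--McMullen sponges in $\R^d$, and ended by asking for the dimensions of more general diagonal self-affine sets. Sponges with a coordinate ordering were then handled in \cite{dfsu}. In these examples the fullest columns usually push the Assouad dimension above the Hausdorff and box dimensions.

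For the Hausdorff dimension, such alignment is known to be exceptional. Falconer \cite{falconer88} and Solomyak \cite{solomyak} proved that, for matrices of norm less than $1/2$ and almost all translations, the Hausdorff and box dimensions equal the \emph{affinity dimension}, which depends only on the matrices. Explicit conditions for this equality are now available \cite{bhr, lpz}. Whether there is a comparable generic formula for Assouad type dimensions is a basic question in the subject, see \cite{fraserbook}. In the plane, the Assouad dimension has been expressed through projections and slices \cite{bkr, bky, fraserrutar, anttilarutar}, which leaves the problem of finding the largest slice.

In this paper we prove such a generic formula in every ambient dimension, for a class of matrices which includes all diagonal, all conformal and all dominated systems. The same estimate solves, for this class, a problem left open by Falconer \cite{falconer99}: his almost sure formula for the $L^q$ dimensions of self-affine measures was proved only for $1<q\le2$. Larger $q$ were reached by Falconer \cite{falconer10} for a model with independent random perturbations at every step, and in special cases by Barral and Feng \cite{barralfeng}. On the line, our quasi-Assouad and $L^q$ results follow from the work of Shmerkin \cite{shmerkin}, which rests on an inverse theorem from additive combinatorics. See \cite{corsoshmerkin} for an extension to certain conformal systems in higher dimensions.

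The two problems share one difficulty. Transversality shows that a \emph{given} point is unlikely to lie in a crowded part of the set. We must control the \emph{worst} point, which moves with the translations. Our solution is to observe that a short subword of the coding of the worst point, taken at a random position, carries almost no information about the translations. The reason is that the translations stay fixed as we move along the coding, so they contribute nothing to its entropy rate. Transversality can then be applied as if the subword had been given in advance. This is an adaptation of an idea in the proofs of Furstenberg's intersection conjecture by Wu \cite{wu} and Austin \cite{austin}, where the slope of a line is a factor of zero entropy. It is also related to the theorems of B\'ar\'any, Simon and \'Spiewak \cite{bss}, in which one null set of parameters serves all ergodic measures. No inverse theorem is needed.

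In Section \ref{examples} we show that some assumption on the matrices is necessary, and we compare our formula with the one for sponges.

\subsection{Assouad type dimensions and $L^q$ dimensions}

Let $F\subseteq\R^d$ be non-empty and compact. We write $B(x,R)$ for an open ball and $N_r(E)$ for the least number of sets of diameter at most $r$ that cover $E$. The \emph{Assouad dimension} $\dimA F$ is the infimum of those $s$ for which there is a constant $C$ with
\begin{equation} \label{assouaddef}
N_r(F\cap B(x,R)) \ \le \ C\,(R/r)^s
\end{equation}
for all $x\in F$ and $0<r<R<1$. Fix $\theta\in(0,1)$. Requiring \eqref{assouaddef} only for $r=R^{1/\theta}$ gives the \emph{Assouad spectrum} $\dimA^\theta F$ of Fraser and Yu \cite{fraseryu}. Requiring it for $r\le R^{1/\theta}$, and then letting $\theta\to1$, gives the \emph{quasi-Assouad dimension} $\dimqA F$ of L\"u and Xi \cite{luxi}. One always has
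\[
\dimH F \ \le \ \overline{\dim}_{\mathrm B}F \ \le \ \dimA^\theta F \ \le \ \dimqA F \ \le \ \dimA F,
\]
see \cite{fraserbook}. For $q>1$, the $L^q$ \emph{dimension} of a compactly supported probability measure $\mu$ is
\[
D_q(\mu) \ = \ \lim_{\delta\to0}\frac{\log\sum_Q\mu(Q)^q}{(q-1)\log\delta},
\]
where the sum is over the cubes of the $\delta$-mesh. We write $\underline D_q$ and $\overline D_q$ for the lower and upper limits.

\subsection{Self-affine sets and split systems}

Let $\I=\{1,\dots,N\}$ with $N\ge2$. Throughout, $(A_i)_{i\in\I}$ are invertible $d\times d$ matrices with
\[
\|A_i\|<1/2 \qquad (i\in\I).
\]
For $t=(t_1,\dots,t_N)\in\R^{dN}$, put $f_i^t(x)=A_ix+t_i$. Let $K_t$ be the unique non-empty compact set with $K_t=\bigcup_i f_i^t(K_t)$. The \emph{strong separation condition} (SSC) asks that this union be disjoint. For a strictly positive probability vector $p$, let $\mu_{t,p}$ be the unique probability measure with $\mu_{t,p}=\sum_i p_i\,\mu_{t,p}\circ (f_i^t)^{-1}$.

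For a finite word $w=w_1\cdots w_n\in\I^*$, write $|w|=n$ and $A_w=A_{w_1}\cdots A_{w_n}$, and define $f_w^t$ and $p_w$ similarly. Let $\alpha_1(w)\ge\dots\ge\alpha_d(w)$ be the singular values of $A_w$. Put $\varphi^0=1$ and
\[
\varphi^s(w)=\alpha_1(w)\cdots\alpha_{j-1}(w)\,\alpha_j(w)^{s-j+1} \qquad (j-1<s\le j\le d).
\]
This function is submultiplicative in $w$. The \emph{affinity dimension} is
\[
s_0=\inf\Big\{s\in[0,d] : \sum_{w\in\I^*}\varphi^s(w)<\infty\Big\},
\]
with $s_0=d$ if the set is empty. Falconer's candidate for the $L^q$ dimension is
\[
d_q(p)=\sup\Big\{s\in[0,d] : \sum_{w\in\I^*}p_w^q\,\varphi^s(w)^{1-q}<\infty\Big\}.
\]

A tuple of matrices is \emph{conformal} if each matrix is a multiple of an orthogonal matrix. It is \emph{dominated} if there are $C,c>0$ such that every ratio of consecutive singular values satisfies $\alpha_{j+1}(w)/\alpha_j(w)\le Ce^{-c|w|}$ for all words $w$. Domination is an open condition, and holds for example when all minors of all the matrices are positive \cite{bochi}.

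\begin{defn}
The tuple $(A_i)_{i\in\I}$ is \emph{split} if $\R^d$ is an orthogonal direct sum of subspaces, each preserved by all the $A_i$, on each of which the tuple is conformal or dominated.
\end{defn}

Every tuple of diagonal matrices is split. No ordering of the coordinates is required.

\section{Results} \label{results}

Our first theorem says that a typical self-affine set has no region that is denser than average by a power of the scale. It allows overlaps. Here and below, `almost every' refers to Lebesgue measure on $\R^{dN}$.

\begin{thm} \label{mainthm}
Suppose $(A_i)_{i\in\I}$ is split. For almost every $t$ and every $\eps>0$ there is a constant $C$ such that
\[
N_r(K_t\cap B(x,R)) \ \le \ C\,r^{-\eps}\,(R/r)^{s_0} \qquad (x\in\R^d,\ 0<r<R<1).
\]
Consequently, for almost every $t$ and all $\theta\in(0,1)$,
\[
\dimH K_t \ = \ \dimA^\theta K_t \ = \ \dimqA K_t \ = \ s_0.
\]
\end{thm}

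The factor $r^{-\eps}$ cannot be removed in general. Already on the line there are systems with $s_0<1$ for which $\dimA K_t=1$ on a set of translations of positive measure, as one sees by combining \cite{pss} and \cite{fhor}. So the Assouad dimension itself needs a separation condition. For $1\le j\le d$ and $0<r<1$, let
\[
\W_j(r)=\{w\in\I^* : \alpha_j(w)\le r<\alpha_j(w^-)\},
\]
where $w^-$ is $w$ with its last letter removed.

\begin{defn}
We call $K_t$ \emph{$j$-separated} if there is a constant $C$ such that, for each $R\in(0,1)$, every ball of radius $R$ meets $f^t_w(K_t)$ for at most $C$ words $w\in\W_j(R)$.
\end{defn}

The SSC implies $d$-separation. Indeed, if the first level pieces are $\Delta$ apart, then the pieces indexed by $\W_d(R)$ are at least $\Delta R$ apart.

\begin{thm} \label{assouadthm}
Suppose $(A_i)_{i\in\I}$ is split, and let $j$ be an integer with $s_0<j\le d$. For almost every $t$ such that $K_t$ is $j$-separated,
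\[
s_0 \ \le \ \dimA K_t \ \le \ \max\{s_0,\,j-1\}.
\]
In particular, if $s_0\ge d-1$, then $\dimA K_t=s_0$ for almost every $t$ satisfying the SSC.
\end{thm}

In our result for measures, the null set does not depend on $p$ or $q$.

\begin{thm} \label{lqthm}
Suppose $(A_i)_{i\in\I}$ is split. For almost every $t$, we have
\[
D_q(\mu_{t,p}) \ = \ d_q(p)
\]
for all strictly positive probability vectors $p$ and all $q>1$.
\end{thm}

The theorems of Falconer and Solomyak for the Hausdorff dimension, and for $1<q\le2$, need no assumption on the matrices beyond the norm bound. Theorems \ref{mainthm} and \ref{lqthm} do need one.

\begin{thm} \label{counterthm}
There are four invertible $2\times2$ matrices of norm less than $1/2$, and a non-empty open set of translations satisfying the SSC, on which $\dimqA K_t>s_0$ and $\underline D_q(\mu_{t,p})<d_q(p)$ for the uniform vector $p$ and all $q\ge16$.
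\end{thm}

\section{Proofs} \label{proofs}

Section \ref{notation} sets up the geometry and states one estimate, Proposition \ref{key}, from which the three positive results follow. We prove it in Sections \ref{local} and \ref{entropy}. Theorems \ref{mainthm} and \ref{assouadthm} are deduced in Section \ref{covering}, and Theorem \ref{lqthm} in Section \ref{lq}. Theorem \ref{counterthm} is proved in Section \ref{counter}.

\subsection{Notation and the main estimate} \label{notation}

Assume that $(A_i)_{i\in\I}$ is split. Since $K_{ct}=cK_t$, and likewise for the measures, it suffices to consider $t$ in the cube
\[
\Omega=\big[-\tfrac{1}{2\sqrt d},\tfrac{1}{2\sqrt d}\big]^{dN}.
\]
Let $\PP$ be normalised Lebesgue measure on $\Omega$ and let $\B$ be the closed unit ball of $\R^d$. For $t\in\Omega$ we have $f_i^t(\B)\subseteq\B$, so $K_t\subseteq\B$. Put $x_w(t)=f_w^t(0)$, so that $f_w^t(\B)=x_w(t)+A_w\B$.

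The next lemma contains all that we use about split tuples. It labels the axes of these ellipsoids consistently, and shows that the corresponding directions in $\B$ are nearly determined by the last few letters of $w$.

\begin{lma} \label{frames}
There are constants $C_0\ge1$ and $c_0>0$, and for each word $w$ there are numbers $\ell_1(w),\dots,\ell_d(w)$ and an orthonormal basis $e_1(w),\dots,e_d(w)$, such that for all words $w,v$ and all $i$:
\begin{enumerate}
\item[(a)] the vectors $A_we_i(w)$ are pairwise orthogonal and have lengths $\ell_i(w)$;
\item[(b)] $C_0^{-1}\ell_i(w)\ell_i(v)\le\ell_i(wv)\le C_0\,\ell_i(w)\ell_i(v)$, and $\ell_i(wv)\le\ell_i(w)$;
\item[(c)] $|e_i(wv)\pm e_i(v)|\le C_0e^{-c_0|v|}$ for some choice of sign.
\end{enumerate}
\end{lma}

\begin{proof}
We may treat each invariant subspace separately. In the conformal case, use a fixed basis. In the dominated case, let $\ell_i(w)=\alpha_i(w)$ and let $e_i(w)$ be corresponding right singular vectors. Then (a) and the last inequality in (b) are clear.

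Bochi and Gourmelon \cite{bochi} proved that a dominated tuple, viewed as a cocycle over the two-sided full shift, has a continuous invariant splitting into lines, each dominating the next. By compactness, unit vectors along these lines form uniformly non-degenerate bases. Hence the factor by which $A_w$ scales the $i$th line is comparable to $\alpha_i(w)$, uniformly in the base point. These factors are multiplicative, which gives (b).

For (c), let $V_j(w)$ be the span of the $e_i(w)$ with $i>j$. If $a$ is a letter and $y\in V_j(w)$ is a unit vector, then
\[
\alpha_j(aw)\operatorname{dist}(y,V_j(aw)) \ \le \ |A_aA_wy| \ \le \ \alpha_{j+1}(w).
\]
Since $\alpha_j(aw)$ is comparable to $\alpha_j(w)$, the orthogonal projections onto $V_j(w)$ and $V_j(aw)$ differ by $O(e^{-c|w|})$. Summing a geometric series, those onto $V_j(v)$ and $V_j(wv)$ differ by $O(e^{-c|v|})$. Using this for $j=i-1$ and $j=i$ gives (c).
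\end{proof}

The $\ell_i(w)$ are the singular values of $A_w$ in some order. For $\lambda\in[0,1]^d$, write $\ell^\lambda(w)=\prod_i\ell_i(w)^{\lambda_i}$ and $|\lambda|=\sum_i\lambda_i$. Then
\begin{equation} \label{phimax}
\varphi^s(w)=\max\{\ell^\lambda(w) : \lambda\in[0,1]^d,\ |\lambda|=s\}.
\end{equation}

The application to measures requires us to group letters into blocks. So fix $b\in\mathbb N$, let $\A=\I^b$, and put $\beta=\min_{a\in\A}\alpha_d(a)$. Until the end of Section \ref{entropy}, letters, words and lengths refer to the alphabet $\A$. The following is the usual transversality lemma of \cite{falconer88, solomyak}.

\begin{lma} \label{transversality}
If $u,\xi\in\A^*$ begin with different letters, then $x_u(t)-x_\xi(t)$ lies in $2\B$, and its distribution under $\PP$ has a density bounded by a constant independent of $u$ and $\xi$.
\end{lma}

\begin{proof}
Removing a common prefix from $\I^*$ of length less than $b$ changes the density by a bounded factor. So we may assume that $u$ and $\xi$ begin with distinct $i,i'\in\I$. Let $\gamma=\max_i\|A_i\|$. Then
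\[
x_u(t)-x_\xi(t)=(\mathrm{Id}+T)t_i-(\mathrm{Id}+T')t_{i'}+(\text{terms in the other translations}),
\]
where $\|T\|+\|T'\|\le2\gamma/(1-\gamma)$. One of $T,T'$, say $T$, therefore has norm at most $\gamma/(1-\gamma)<1$. Thus $|\det(\mathrm{Id}+T)|$ is bounded below, and we conclude by integrating in $t_i$ first.
\end{proof}

A \emph{weight} is a pair $(\lambda,\nu)$, where $\lambda\in[0,1]^d$ and $\nu\colon\A^*\to(0,\infty)$ satisfies $\nu(\emptyset)=1$ and, for some constant $C$ and all $w,v,n$,
\begin{equation} \label{weight}
C^{-1}\le\frac{\nu(wv)}{\nu(w)\nu(v)}\le C, \qquad \nu(w)\le C\ell^\lambda(w), \qquad \sum_{w\in\A^n}\nu(w)\le C.
\end{equation}
Given a weight and $R>0$, put
\[
U_R(w)=\nu(w)\prod_{i=1}^d\max\{\ell_i(w),R\}^{-\lambda_i}.
\]
For $x\in\R^d$, define
\[
Z_n(t;w,x,R)=\sum_{\substack{u\in\A^n\\ f^t_{wu}(\B)\cap B(x,R)\ne\emptyset}}\frac{U_R(wu)}{U_R(w)}, \qquad\qquad Z_n(t)=\sup_{w,x,R}Z_n(t;w,x,R).
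\]

\begin{prop}[Main estimate] \label{key}
Fix $b$ and a weight. For almost every $t\in\Omega$ and every $\eps>0$, there is a constant $C$ such that $Z_n(t)\le Ce^{\eps n}$ for all $n\ge0$.
\end{prop}

In the proof, constants implied by $\lesssim$ and $\asymp$ depend only on the matrices, $b$ and the weight. Given $w$ and $R$, put $\eta_i=\min\{1,R/\ell_i(w)\}$. By Lemma \ref{frames}(b),
\begin{equation} \label{ratio}
\frac{\max\{\ell_i(wu),R\}}{\max\{\ell_i(w),R\}}\asymp\max\{\ell_i(u),\eta_i\}, \qquad
\frac{U_R(wu)}{U_R(w)}\asymp\nu(u)\prod_{i=1}^d\max\{\ell_i(u),\eta_i\}^{-\lambda_i}.
\end{equation}
In particular the last ratio is always $\lesssim1$, and it is $\asymp1$ when $u$ is a single letter.

\subsection{A local estimate from transversality} \label{local}

Choose $M\in\mathbb N$ with $2^{-M}\le\beta$ and $e^{-c_0M}\le\beta$. For $k\ge1$, let $\cS_k$ be a partition of $\Omega$ into congruent cubes of side at most $\beta^k/\sqrt d$. If $t,t'$ lie in the same cube, then
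\begin{equation} \label{cell}
|x_u(t)-x_u(t')|\le2\beta^k \qquad\text{for every word } u.
\end{equation}

Let $v,\xi\in\A^{Mk}$ and $S\in\cS_k$. We think of $v$ as the recent past and $\xi$ as the near future of a word whose ellipsoid meets a ball. Define
\[
F(v\xi,S)=\sup Z_k(t;w,x,R),
\]
where the supremum is over all $t\in S$, all words $w$ ending in $v$, and all balls $B(x,R)$ which meet $f^t_{w\xi}(\B)$.

\begin{lma} \label{maximal}
For all $k\ge1$ and all $v,\xi\in\A^{Mk}$,
\[
\frac1{\#\cS_k}\sum_{S\in\cS_k}F(v\xi,S) \ \lesssim \ k^{d+1}.
\]
\end{lma}

\begin{proof}
We first reduce the supremum to polynomially many cases. Define the \emph{type} of a pair $(w,R)$, with $w$ ending in $v$, to be the vector
\[
\big(\lfloor\log_2\max\{\eta_i,\beta^k\}\rfloor\big)_{i=1}^d.
\]
There are $\lesssim k^d$ types. Choose a representative $(w',R')$ of each, with associated numbers $\eta_i'$. For each word $u$ put
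\[
E_u=A_u\B+R'A_{w'}^{-1}\B, \qquad m_i(u)=\max\{\ell_i(u),\eta_i'\}.
\]

Let $(t,w,x,R)$ be admissible in the definition of $F(v\xi,S)$, and let $(w',R')$ represent the type of $(w,R)$. Let $u\in\A^k$ be counted in $Z_k(t;w,x,R)$. Since $\ell_i(u)\ge\beta^k$, \eqref{ratio} gives
\begin{equation} \label{sameweight}
\frac{U_R(wu)}{U_R(w)}\asymp\nu(u)\prod_i m_i(u)^{-\lambda_i}.
\end{equation}
Both $f^t_{wu}(\B)$ and $f^t_{w\xi}(\B)$ meet $B(x,R)$, and $A_\xi\B\subseteq\beta^k\B\subseteq A_u\B$. Therefore
\[
x_u(t)-x_\xi(t)\in y+2A_u\B \qquad\text{for some } y \text{ with } |A_wy|\le2R \text{ and } |y|\le4.
\]
Write $y=\sum_iy_ie_i(w)$. Then $|y_i|\le4\eta_i\le8(\eta_i'+\beta^k)$. As $w$ and $w'$ both end in $v$, Lemma \ref{frames}(c) shows that $e_i(w)$ is within $2C_0\beta^k$ of $\pm e_i(w')$. Also $\eta_i'e_i(w')\in R'A_{w'}^{-1}\B$ and $\beta^k\B\subseteq A_u\B$. So $y$ lies in a bounded multiple of $E_u$. Together with \eqref{cell}, this gives a constant $C_1\lesssim1$ such that
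\[
x_u(t')-x_\xi(t')\in C_1E_u \qquad\text{for all } t'\in S.
\]
Integrating over $t'$, we obtain
\begin{equation} \label{reduced}
\frac1{\#\cS_k}\sum_{S}F(v\xi,S) \ \lesssim \ \sum_{\text{types}}\ \sum_{u\in\A^k}\nu(u)\prod_i m_i(u)^{-\lambda_i}\ \PP\big(x_u-x_\xi\in C_1E_u\big).
\end{equation}

Now fix a type and $u\in\A^k$. Write $u=zu'$, where $z$ is the longest common prefix of $u$ and $\xi$. We claim that
\begin{equation} \label{probability}
\PP\big(x_u-x_\xi\in C_1E_u\big) \ \lesssim \ \prod_i\frac{m_i(u)}{m_i(z)}.
\end{equation}
This is trivial if $z=u$. Otherwise we use the inequality
\[
\vol(E\cap E')\vol(E+E')\lesssim\vol(E)\vol(E')
\]
for origin-symmetric convex bodies $E,E'$. (By John's theorem it suffices to check this for ellipsoids, and two ellipsoids can be diagonalised simultaneously.) By Lemma \ref{transversality}, the probability in \eqref{probability} is
\[
\lesssim\frac{\vol(C_1E_u\cap2A_z\B)}{\vol(A_z\B)}\lesssim\frac{\vol(E_u)}{\vol(E_u+A_z\B)}\le\frac{\vol(E_u)}{\vol(E_z)}.
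\]
The set $A_{w'}E_u=A_{w'u}\B+R'\B$ has volume $\asymp\prod_i\max\{\ell_i(w'u),R'\}$, and similarly for $z$. So \eqref{probability} follows from \eqref{ratio}.

Since $m_i(u)\le m_i(z)$ and $0\le\lambda_i\le1$, the term of \eqref{reduced} indexed by $u$ is
\[
\lesssim\nu(z)\nu(u')\prod_i\frac{m_i(u)^{1-\lambda_i}}{m_i(z)}\le\nu(u')\,\frac{\nu(z)}{\prod_im_i(z)^{\lambda_i}}\le\nu(u')\,\frac{\nu(z)}{\ell^\lambda(z)}\lesssim\nu(u').
\]
There are $k+1$ possible prefixes $z$. For each, the sum of $\nu(u')$ is $\lesssim1$ by \eqref{weight}. Summing over types completes the proof.
\end{proof}

\subsection{Entropy and the proof of the main estimate} \label{entropy}

We write $H$ for Shannon entropy and $I$ for mutual information. We use Gibbs' inequality in the following form. If $X$ takes values in a finite set $\mathcal X$, and $g\colon \mathcal X\to(0,\infty)$, then
\begin{equation} \label{gibbs}
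H(X)+\E\log g(X)\le\log\sum_{x\in\mathcal X}g(x),
\end{equation}
with equality when the law of $X$ is proportional to $g$.

The point of the next lemma is that its bound does not depend on how fine the partition is.

\begin{lma} \label{information}
Let $t$ be a random point of $\Omega$, and for each $n$ let $Y^n$ be a random word in $\A^n$, jointly distributed with $t$. For $l\le n$, let $W^n_l$ be the subword of $Y^n$ of length $l$ whose starting position is uniform in $\{1,\dots,n-l+1\}$ and independent of $(t,Y^n)$. There are an infinite set $\mathcal N\subseteq\mathbb N$ and a function $\omega(l)=o(l)$ with the following property. If $S$ is the cell containing $t$ in any finite Borel partition of $\Omega$, then for every $l$,
\[
\limsup_{n\in\mathcal N}I(S;W_l^n)\le\omega(l).
\]
\end{lma}

\begin{proof}
By a diagonal argument, choose $\mathcal N$ so that $H(W_l^n)$ converges along $\mathcal N$ for every $l$, and call the limit $h_l$. Suppose $W$ is the subword of $W^n_{l'}$ of length $l$ at a fixed position. Then the laws of $(S,W)$ and $(S,W_l^n)$ differ by $O(l'/n)$ in total variation, so the corresponding entropies differ by $o(1)$ as $n\to\infty$.

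It follows that $h_{l+l'}\le h_l+h_{l'}$, and so $h_l/l\to h:=\inf_l h_l/l$. It also follows, on cutting $W^n_{jl}$ into $j$ words of length $l$, that for every fixed $j$,
\[
H(W^n_{jl})\le H(S)+H(W^n_{jl}\mid S)\le H(S)+jH(W_l^n\mid S)+o(1).
\]
Hence $\liminf_{n\in\mathcal N}H(W_l^n\mid S)\ge(h_{jl}-H(S))/j\ge lh-H(S)/j$. Letting $j\to\infty$ proves the lemma with $\omega(l)=h_l-lh$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
Since $f^t_{wuu'}(\B)\subseteq f^t_{wu}(\B)$, we have $Z_{n+n'}(t)\le Z_n(t)Z_{n'}(t)$. So $\frac1n\log Z_n(t)$ converges to its infimum. The balls are open and $U_R$ is continuous in $R$, so the supremum defining $Z_n(t)$ may be restricted to rational $x$ and $R$. In particular $Z_n$ is a Borel function.

Suppose the proposition is false. Then there are $\sigma>0$ and a Borel set $\Omega'\subseteq\Omega$ with $\PP(\Omega')>0$ such that $Z_n(t)>e^{\sigma n}$ for all $t\in\Omega'$ and all $n\ge1$. Enumerate the triples $(w,x,R)$ with $x$ and $R$ rational. For each $n$ and $t\in\Omega'$, take the first triple with $Z_n(t;w,x,R)>e^{\sigma n}$.

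Choose $t$ uniformly from $\Omega'$. Given $t$, choose $Y=Y^n$ among the words counted in $Z_n(t;w,x,R)$, with probability proportional to $U_R(wY)$. Let $\mathcal N$ and $\omega$ be given by Lemma \ref{information}.

Write $Y|_m$ for the prefix of $Y$ of length $m$, and put
\[
\Phi_m=H(Y|_m\mid t)+\E\log\frac{U_R(wY|_m)}{U_R(w)} \qquad (0\le m\le n).
\]
Then $\Phi_0=0$, and $\Phi_n\ge\sigma n$ by the equality case of \eqref{gibbs}. Also $|\Phi_{m+1}-\Phi_m|\lesssim1$ by \eqref{ratio}.

Fix $k$, and let $S\in\cS_k$ be the cube containing $t$. For $Mk\le m\le n-Mk$, let $W^{(m)}$ be the subword of $Y$ occupying positions $m-Mk+1,\dots,m+Mk$. The ellipsoid $f^t_{wy}(\B)$ meets $B(x,R)$ for every prefix $y$ of $Y$. So \eqref{gibbs}, applied to the next $k$ letters conditionally on $t$ and $Y|_m$, and the definition of $F$ give
\[
\Phi_{m+k}-\Phi_m \ \le \ \E\log Z_k(t;wY|_m,x,R) \ \le \ \E\log F(W^{(m)},S).
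\]
Sum over $Mk\le m\le n-Mk$. The left side telescopes to $k\Phi_n+O_k(1)$. Writing $W=W^n_{2Mk}$, we obtain
\begin{equation} \label{lower}
k\sigma n-O_k(1) \ \le \ (n-2Mk+1)\,\E\log F(W,S).
\end{equation}

On the other hand, \eqref{gibbs} applied to $S$ conditionally on $W$, together with Lemma \ref{maximal}, gives
\[
\E\log F(W,S) \ \le \ \log\big(C k^{d+1}\,\#\cS_k\big)-H(S)+I(S;W),
\]
with $C$ independent of $k$ and $n$. Each value of $S$ has probability at most $1/(\#\cS_k\,\PP(\Omega'))$, so $H(S)\ge\log(\#\cS_k\,\PP(\Omega'))$. Insert these bounds in \eqref{lower}, divide by $n$, and let $n\to\infty$ along $\mathcal N$. We get
\[
k\sigma \ \le \ \log\frac{Ck^{d+1}}{\PP(\Omega')}+\omega(2Mk).
\]
This holds for every $k$, but the right side is $o(k)$. This contradiction completes the proof.
\end{proof}

\subsection{Upper bounds for the Assouad type dimensions} \label{covering}

We now prove Theorems \ref{mainthm} and \ref{assouadthm}. The lower bounds follow from the equality $\dimH K_t=s_0$ for almost every $t$ \cite{falconer88, solomyak}. The upper bounds are trivial if $s_0=d$, so assume $s_0<d$. Take $b=1$.

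Let $s\in(s_0,d)$ be rational but not an integer, and let $j=\lceil s\rceil$. Let $\Lambda$ be the finite set of vectors in $[0,1]^d$ having $j-1$ coordinates equal to $1$, one equal to $s-j+1$, and the rest equal to $0$. For $\lambda\in\Lambda$ the pair $(\lambda,\ell^\lambda)$ is a weight, by Lemma \ref{frames}(b), \eqref{phimax} and the convergence of $\sum_w\varphi^s(w)$. The associated function is
\[
U^\lambda_R(w)=\prod_i\min\{1,\ell_i(w)/R\}^{\lambda_i}\le1.
\]
Fix $t$ satisfying the conclusion of Proposition \ref{key} for all of these countably many weights, and fix $\eps>0$. Implied constants may now depend on $t$, $s$ and $\eps$.

Let $0<r<R<1$ and $v\in\W_j(r)$, so that $\beta r<\alpha_j(v)\le r$. The set $f_v^t(\B)\cap B(x,R)$ lies in a box with sides $2\min\{\alpha_i(v),R\}$. Hence
\begin{equation} \label{onepiece}
N_r\big(f_v^t(\B)\cap B(x,R)\big) \ \lesssim \ \prod_{i<j}\frac{\min\{\alpha_i(v),R\}}{r} \ \lesssim \ \Big(\frac Rr\Big)^s\sum_{\lambda\in\Lambda}U_R^\lambda(v).
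\end{equation}

Let $w$ be either the empty word or an element of $\W_j(R)$. Then $f_w^t(K_t)$ is covered by the sets $f^t_{wu}(\B)$ with $wu\in\W_j(r)$. For such $u$ we have $\beta r<\alpha_j(wu)\le2^{-|u|}\alpha_j(w)$, so $|u|\le L:=\log_2(\alpha_j(w)/(\beta r))$. Sum \eqref{onepiece} over those $v=wu$ whose ellipsoid meets $B(x,R)$, and apply Proposition \ref{key} to each length $|u|$. This gives
\begin{equation} \label{coverbound}
N_r\big(f_w^t(K_t)\cap B(x,R)\big) \ \lesssim \ \Big(\frac Rr\Big)^s\sum_{0\le n\le L}e^{\eps n} \ \lesssim \ \Big(\frac Rr\Big)^s\Big(\frac{\alpha_j(w)}{r}\Big)^{2\eps}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{mainthm}]
Taking $w$ empty in \eqref{coverbound}, we find
\[
N_r(K_t\cap B(x,R))\lesssim r^{-(s-s_0)-2\eps}(R/r)^{s_0}.
\]
As $s-s_0$ and $\eps$ can be arbitrarily small, this is the first assertion. If $r\le R^{1/\theta}$, then $1/r\le(R/r)^{1/(1-\theta)}$. So the first assertion implies $\dimqA K_t\le s_0$.
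\end{proof}

\begin{proof}[Proof of Theorem \ref{assouadthm}]
Choose $s$ with $\max\{s_0,j-1\}<s<j$. If $K_t$ is $j$-separated, then $K_t\cap B(x,R)$ is covered by boundedly many sets $f_w^t(K_t)$ with $w\in\W_j(R)$. Each of these has $\alpha_j(w)\le R$, so \eqref{coverbound} yields
\[
N_r(K_t\cap B(x,R))\lesssim(R/r)^{s+2\eps}.
\]
Let $\eps\to0$ and let $s$ decrease to $\max\{s_0,j-1\}$. The last assertion of the theorem is the case $j=d$.
\end{proof}

\subsection{The $L^q$ dimensions} \label{lq}

Write $\mu=\mu_{t,p}$. The inequality $\overline D_q(\mu)\le d_q(p)$ holds for all $t$ and is due to Falconer \cite{falconer99}. We recall the argument.

Let $s\in(d_q(p),d)$, let $j=\lceil s\rceil$, and put $g(w)=p_w^q\varphi^s(w)^{1-q}$. Since $s>d_q(p)$, the sums $\sum_{|w|=n}g(w)$ are unbounded, so one of them, with $n\ge1$, is at least $1$. Let $\W$ consist of the words over $\I^n$ at which $\alpha_j$ first drops below $\delta$. As $g$ is supermultiplicative, $\sum_{w\in\W}g(w)\ge1$. For $w\in\W$, the set $f_w^t(K_t)$ meets $O(\varphi^s(w)\delta^{-s})$ cubes of the $\delta$-mesh. By convexity, $\sum_Q\mu(Q)^q$ is at least a constant multiple of $\delta^{s(q-1)}\sum_{w\in\W}g(w)$. Hence $\overline D_q(\mu)\le s$. The bound $\overline D_q(\mu)\le d$ is automatic.

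For the reverse inequality, we first replace $\varphi^s$ by a single product $\ell^\lambda$.

\begin{lma} \label{minimax}
Let $0<s<d_q(p)$. For every $b$ there is $\lambda^*\in[0,1]^d$ with $|\lambda^*|=s$ and
\[
\sum_{a\in\I^b}p_a^q\,\ell^{\lambda^*}(a)^{1-q} \ \le \ (e^2C_0)^{d(q-1)}.
\]
\end{lma}

\begin{proof}
Let $\lambda^*$ minimise the sum over $\{\lambda\in[0,1]^d:|\lambda|=s\}$, and call the minimum $G$. Let $a_1,a_2,\dots$ be independent elements of $\I^b$ with law $G^{-1}p_a^q\ell^{\lambda^*}(a)^{1-q}$. Differentiating at the minimum shows that
\[
\E\log\ell^\lambda(a_1)\le\E\log\ell^{\lambda^*}(a_1)
\]
for all $\lambda$ in this set. By the law of large numbers, for large $n$ and with probability at least $1/2$, each of the $d$ sums $\sum_{m\le n}\log\ell_i(a_m)$ is within $n$ of its mean. On this event, \eqref{phimax} and Lemma \ref{frames}(b) give
\[
\varphi^s(a_1\cdots a_n)\le(e^2C_0)^{dn}\prod_{m\le n}\ell^{\lambda^*}(a_m).
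\]
Consequently
\[
\sum_{w\in\I^{bn}}p_w^q\varphi^s(w)^{1-q} \ \ge \ \tfrac12\,G^n(e^2C_0)^{-dn(q-1)}.
\]
The left side is bounded in $n$ because $s<d_q(p)$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lqthm}]
Consider the weights, for all $b$, in which $\lambda$ is rational and $\nu$ is multiplicative and takes rational values. There are countably many. Fix $t\in\Omega$ satisfying the conclusion of Proposition \ref{key} for all of them.

Let $p$ and $q>1$ be arbitrary, let $0<s<d_q(p)$, and let $b$ be large. Take $\lambda^*$ from Lemma \ref{minimax}. Choose a rational $\lambda$ with $0\le\lambda_i\le\lambda_i^*$ for all $i$ and $|\lambda|\ge s-1/b$. For $a\in\A=\I^b$ choose a rational $\nu(a)$ with
\[
\tfrac12\min\{p_a,C_0^{-d}\ell^\lambda(a)\} \ \le \ \nu(a) \ \le \ \min\{p_a,C_0^{-d}\ell^\lambda(a)\},
\]
and extend $\nu$ multiplicatively to $\A^*$. Then $\sum_a\nu(a)\le1$ and $\nu(w)\le\ell^\lambda(w)$, so $(\lambda,\nu)$ is a weight. Since $\ell^\lambda\ge\ell^{\lambda^*}$, Lemma \ref{minimax} gives
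\begin{equation} \label{moment}
\sum_{a\in\A}p_a^q\nu(a)^{1-q} \ \le \ 2^{q-1}\Big(1+C_0^{d(q-1)}\sum_{a\in\A}p_a^q\ell^{\lambda}(a)^{1-q}\Big) \ \le \ C_2,
\end{equation}
where $C_2\ge1$ does not depend on $b$.

Let $\delta$ be small, and let $n$ be the least integer with $2^{-bn}\le\delta$. For a cube $Q$ of the $\delta$-mesh, let $\A(Q)$ be the set of $w\in\A^n$ such that $f_w^t(\B)$ meets $Q$. Each $w$ belongs to boundedly many of the sets $\A(Q)$. The cube $Q$ lies in a ball of radius $R=\sqrt d\,\delta$, and we have $U_R(\emptyset)=1$ and $U_R(w)=\nu(w)R^{-|\lambda|}$ for $w\in\A^n$. So Proposition \ref{key}, with $\eps=1$, shows that
\[
\sum_{w\in\A(Q)}\nu(w) \ \le \ Ce^n\delta^{|\lambda|},
\]
with $C$ independent of $\delta$ and $Q$. By H\"older's inequality,
\[
\mu(Q)^q \ \le \ \Big(\sum_{w\in\A(Q)}p_w\Big)^q \ \le \ \big(Ce^n\delta^{|\lambda|}\big)^{q-1}\sum_{w\in\A(Q)}p_w^q\nu(w)^{1-q}.
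\]
Summing over $Q$ and using \eqref{moment}, we get $\sum_Q\mu(Q)^q\le C'\,(e^{q-1}C_2)^n\,\delta^{|\lambda|(q-1)}$. Since $n\le1+b^{-1}\log_2(1/\delta)$, it follows that
\[
\underline D_q(\mu) \ \ge \ s-\frac1b-\frac{\log_2(e^{q-1}C_2)}{b(q-1)}.
\]
Let $b\to\infty$ and then $s\to d_q(p)$.
\end{proof}

\section{Further discussion and examples} \label{examples}

We first compare Theorem \ref{assouadthm} with the formula for sponges. We then prove Theorem \ref{counterthm} and list some questions that our method leaves open.

\subsection{Worked example}

Divide the unit cube into a $3\times4\times27$ grid. Choose $14$ cells whose third digits are $0,2,4,\dots,26$, in such a way that one of the $12$ vertical columns contains three cells and each of the others contains one. The resulting Bedford--McMullen sponge satisfies the SSC. By the formula of Fraser and Howroyd \cite{fraserhowroyd}, its Assouad dimension is
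\[
1+1+\frac{\log3}{\log27}=\frac73.
\]
All the linear parts equal $\operatorname{diag}(1/3,1/4,1/27)$, so the affinity dimension is
\[
s_0=2+\frac{\log(14/12)}{\log27}\approx2.047.
\]
The SSC persists under small changes of the translations. By Theorem \ref{assouadthm}, almost every sufficiently small perturbation has Hausdorff, box and Assouad dimension all equal to $s_0$. This includes control of every vertical line, although the projections of the perturbed pieces to the horizontal plane overlap heavily.

\subsection{A system for which the formulae fail on an open set} \label{counter}

The proof of Lemma \ref{maximal} used that the singular directions of $A_w$ are nearly determined by the last few letters of $w$. In the following example, a direction can instead be selected by one word and then preserved by a long string of homotheties. It can thus be aimed along a large slice. That slices in such directions raise the Assouad dimension was shown in \cite{bkr, bky}.

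\begin{proof}[Proof of Theorem \ref{counterthm}]
Let $\rho=1/100$ and
\[
A_1=A_2=\rho\begin{pmatrix}1&0\\0&1\end{pmatrix},\qquad A_3=\rho\begin{pmatrix}1&0\\0&1/2\end{pmatrix},\qquad A_4=\rho\begin{pmatrix}1&1\\0&1/2\end{pmatrix}.
\]
Let $t_1,\dots,t_4$ be within $1/100$ of $(0,0)$, $(-1,1)$, $(3,0)$ and $(6,0)$ respectively, and drop $t$ from the notation. Each $f_i(K)$ lies within $0.15$ of the corresponding point, so the SSC holds.

Put $L_\tau(y)=y_1+\tau y_2$. For $\tau\in[0,2]$ we have $L_\tau\circ A_i=\rho L_{\tau'}$, where $\tau'\in[0,2]$ equals $\tau$, $\tau$, $\tau/2$ or $1+\tau/2$ according to the value of $i$. It follows that $\|A_w\|$ is comparable to $\rho^{|w|}$. Hence, for the uniform vector $p$ and all $q>1$,
\[
s_0=d_q(p)=\frac{\log4}{\log100}.
\]

Given a large $m$, choose $n$ with $2^{-n}\le\rho^m<2^{1-n}$, and put $R=\rho^{n+m}$ and $r=\rho^{n+2m}$. For $w\in\{3,4\}^n$,
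\[
A_wy=\rho^n\big(L_{\tau_w}(y),\,2^{-n}y_2\big),
\]
and $\tau_w$ takes every value in $2^{1-n}\mathbb Z\cap[0,2)$. Let $e=t_2-t_1$, and note that $-e_1/e_2\in(0.9,1.1)$. Fix $w$ with $|\tau_w+e_1/e_2|\le2^{1-n}$. Then $|A_we|\le3\rho^n2^{-n}\le3R$.

For $u\in\{1,2\}^m$, the sets $f_u(K)$ are translates of $\rho^mK$, and they differ from one another by vectors $ce$ with $|c|\le2$. So all $2^m$ sets $f_{wu}(K)$ lie in one ball $B$, centred in $K$, of radius $CR$, where $C$ is an absolute constant.

Fix $y\in K$ and consider the $6^m$ points $f_{wuz}(y)\in B$, where $u\in\{1,2\}^m$ and $z\in\{1,3,4\}^m$. We check that they are more than $r$ apart.
\begin{itemize}
\item The second coordinates of $f_1(K)$ and $f_2(K)$ are at least $1/2$ apart. So for different $u$, the second coordinates of our points differ by at least $\rho^n2^{-n}\rho^{m-1}/2>r$.
\item For every $\tau\in[0,2]$, the sets $L_\tau(f_i(K))$, $i\in\{1,3,4\}$, are at least $1$ apart. So for equal $u$ and different $z$, the first coordinates differ by at least $\rho^{n+m}\rho^{m-1}>r$.
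\end{itemize}
Now $R/r=100^m$, and $n/m\to\log_2100$, so $\log R/\log r$ tends to a limit less than $1$. Therefore
\[
\dimqA K \ \ge \ \frac{\log6}{\log100} \ > \ s_0.
\]

Finally, $\mu(B)\ge2^m4^{-n-m}$, while $R^{s_0}=4^{-n-m}$. As $B$ meets boundedly many cubes $Q$ of the $R$-mesh, there is $c=c(q)>0$ such that
\[
\sum_Q\mu(Q)^q \ \ge \ c\,R^{s_0(q-1)}\,2^{m(q-2-2n/m)}.
\]
Since $2+2\log_2100<16$, the last factor grows like a negative power of $R$ when $q\ge16$. Hence $\underline D_q(\mu)<s_0$.
\end{proof}

\subsection{Open questions}

Theorem \ref{assouadthm} determines the Assouad dimension of a typical split system only when it is $(\lfloor s_0\rfloor+1)$-separated. We do not know whether its upper bound is attained in the remaining cases.

\begin{ques}
For a dominated tuple and almost every $t$, is $\dimA K_t$ always either $s_0$ or an integer?
\end{ques}

The example in Section \ref{counter} contains two exact homotheties, which is a non-generic feature of the matrices.

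\begin{ques}
Do the conclusions of Theorems \ref{mainthm} and \ref{lqthm} hold for almost every tuple of matrices of norm less than $1/2$, whether or not it is dominated?
\end{ques}

Lastly, our argument does not identify any particular $t$ as typical. On the line, exponential separation is a sufficient condition \cite{shmerkin}.

\begin{ques}
Is there an explicit Diophantine condition on the translations of a split system in $\R^d$ which implies the conclusion of Proposition \ref{key}?
\end{ques}

\end{document}
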